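\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Conv}{Conv}
\DeclareMathOperator{\Jac}{Jac}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

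\begin{document}
\title{The Newton polygons of a general curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every convex lattice polygon $Q$ with positive area and every genus $g$, we compute the number of moduli of the complex curves of genus $g$ having a plane model with Newton polygon $Q$. The answer is expressed by two matching numbers read off the boundary of $Q$, and it also holds for models with prescribed multiplicities. This extends Sernesi's theorem on the number of moduli of Severi varieties from the plane to all polarized toric surfaces. In particular, we determine all the Newton polygons of a general curve of genus $g$, which is the Brill--Noether existence theorem for birational models on toric surfaces. The proof rests on a maximal rank property of the nodes of a generic rational plane curve.
\end{abstract}

\maketitle

\section{Introduction}

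Every algebraic curve is birational to the zero set of a Laurent polynomial in two variables, and one may ask which Newton polygons these polynomials can have. For the projective line, C.~D'Andrea and M.~Sombra showed that every convex lattice polygon with positive area occurs, and they computed the dimension of the corresponding family of plane curves~\cite{DS10}. In positive genus there are obstructions. Already for the multiples of the standard triangle, the question amounts to the Brill--Noether problem for plane curves. Here we solve the problem for all polygons and a general curve of any genus. When a general curve has no model with the given polygon, we compute the dimension of the locus of curves that have one.

\medskip
We work over $\C$ and write $\T^2=(\C^\times)^2$. Let $B=(u_1,\dots,u_N)$ be a family of non-zero vectors of $\Z^2$ which span $\R^2$ and add up to zero. Turning them clockwise by a right angle and joining them in the order of their directions gives a convex lattice polygon $P(B)$, in which each $u_i$ is an inner normal of an edge.

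Let $v_1,\dots,v_N$ be distinct points of a smooth projective curve $C$, and consider a morphism
$$
f=(x,y):C\setminus\{v_1,\dots,v_N\}\to\T^2
\quad\text{with}\quad (\ord_{v_i}x,\ord_{v_i}y)=u_i .
$$
The equation of the cycle $f_*C$ has Newton polygon $P(B)$, up to translation. See~\cite[Thm.~1.1]{DS10} for $C=\PP^1$ and~\cite[Thm.~1.1]{ST08} in general. We call $f$ a \emph{model of type $B$} of $C$ if it is birational onto its image. We denote by
$$
\cM_{g,B}\subset \cM_g
$$
the closure, in the moduli space of curves of genus $g$, of the set of curves with a model of type~$B$. Likewise, for a convex lattice polygon $Q$ with positive area, $\cM_{g,Q}$ is the closure of the set of curves birational to the zero set of an irreducible Laurent polynomial with Newton polygon $Q$. No condition is imposed on the singularities. Thus $\cM_{g,Q}$ is the union of the finitely many $\cM_{g,B}$ with $P(B)=Q$. By Baker's inequality, it is empty when $g$ exceeds the number $g_Q$ of interior lattice points of $Q$.

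The answer depends on two combinatorial invariants. Set $Q=P(B)$, and let $\Lambda_i$ be the set of interior lattice points of $Q$ at lattice distance one from the line containing the edge with inner normal $u_i$. An \emph{assignment} on a subset $I\subset\{1,\dots,N\}$ is a choice of a point $\pi(i)\in\Lambda_i$ for each $i\in I$.
\begin{itemize}
\item $\alpha(B)$ is the largest size of a subset $I$ with an assignment such that the vectors $u_i$ sent to any one point are linearly independent.
\item $\beta_j(B)$ is the largest size of a subset $I$ with an injective assignment and with $u_i\notin\R u_j$ for all $i\in I$. We set $\beta(B)=\min_j\beta_j(B)$.
\end{itemize}
We write $\alpha(Q)$ and $\beta(Q)$ for these numbers when $B$ consists of the primitive inner normals of $Q$, each repeated as many times as the lattice length of its edge.

\begin{theorem}\label{main}
Let $B$ be as above, $Q=P(B)$ and $0\le g\le g_Q$. Then $\cM_{g,B}$ is non-empty and
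$$
\codim \cM_{g,B}=\max\{0,\ g-\beta(B),\ 2g-\alpha(B)\}.
$$
The same holds with $Q$ in place of $B$. In particular, for $2\le g\le g_Q$,
$$
\dim\cM_{g,Q}=\min\{3g-3,\ 2g-3+\beta(Q),\ g-3+\alpha(Q)\}.
$$
\end{theorem}

The dimension of a locus always means that of its largest component. This matters because Severi varieties of toric surfaces can be reducible~\cite{LT20}.

\begin{example}
The rectangle $Q=[0,6]\times[0,4]$ has $g_Q=15$. Each long edge has five interior points at distance one, and each short edge has three. Hence $\alpha(Q)=16$ and $\beta(Q)=6$, and all three terms of the formula occur:
$$
\dim\cM_{g,Q}=\begin{cases}3g-3&\text{for }2\le g\le 6,\\ 2g+3&\text{for }6\le g\le 10,\\ g+13&\text{for }10\le g\le 15.\end{cases}
$$
In the second range $\cM_{g,Q}$ is the whole tetragonal locus. In the third, its dimension is that of the Severi variety minus $\dim\Aut(\PP^1\times\PP^1)$.
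\end{example}

Since $\beta(B)\le g_Q$, the case of codimension zero reads as follows.

\begin{corollary}[General Curves]\label{general}
A general curve of genus $g$ has a plane model with Newton polygon $Q$ if and only if
$$
g\le\beta(Q)\quad\text{and}\quad 2g\le\alpha(Q).
$$
It has a model of type $B$ if and only if $g\le\beta(B)$ and $2g\le\alpha(B)$.
\end{corollary}

We deduce Theorem~\ref{main} from a statement about rational curves. For generic $v_1,\dots,v_N$, the parametrization
\begin{equation}\label{param}
f(t)=\prod_{i=1}^N(t-v_i)^{u_i},\qquad\text{where } c^{(k,l)}:=(c^k,c^l),
\end{equation}
is birational~\cite[Prop.~3.1]{DS10}, and its image has $g_Q$ nodes. We take the $v_i$ to be indeterminates, and we call a set of $g$ nodes \emph{independent} if their $2g$ preimages are algebraically independent over $\C$.

\begin{theorem}\label{nodes}
The largest number of independent nodes of the generic parametrization~\eqref{param} is $\min\{\beta(B),\lfloor\alpha(B)/2\rfloor\}$.
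\end{theorem}

Each node defines a plane in a space of differentials, so this is an instance of the matroid parity problem. If the greatest number of independent planes is less than $\lfloor\alpha(B)/2\rfloor$, we find a double circuit in the sense of L.~Lov\'asz~\cite{Lov80}. A count of zeros shows that its relations single out a direction at each point of $\PP^1$. The main step is to prove that this direction is constant, and the obstruction is then the one measured by $\beta(B)$. We borrow the notions of a double circuit and of its partition into classes from~\cite{Lov80}. The use of nodal rational curves in Brill--Noether theory goes back to Castelnuovo and Severi, see~\cite{GH80}.

\medskip
Several cases of Theorem~\ref{main} were known. For the multiples of the standard triangle, the dimension of $\cM_{g,Q}$ is given by the Brill--Noether theorem~\cite{GH80} together with a theorem of E.~Sernesi~\cite{Ser84}. For the maximal genus $g=g_Q$, the locus $\cM_{g,Q}$ is the moduli space of nondegenerate curves. Its dimension was studied by R.~Koelman~\cite{Koe91} and by W.~Castryck and J.~Voight~\cite{CV09}; see~\cite{CDJMS20} for non-maximal polygons and for the tropical counterpart.

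More recently, A.~Cela and C.~Lian raised the problem of extending Brill--Noether theory to toric targets. They showed that maps from a general curve to a toric surface move in families of the expected dimension, apart from covers of curves of low anticanonical degree~\cite{CL25}. This leaves open when such maps exist. Improving on work of G.~Farkas~\cite{Far08}, they settled the existence question for the blow-up of $\PP^r$ along a linear space~\cite{CL26}, which in dimension two is the first Hirzebruch surface. Corollary~\ref{general} settles it for birational maps to every polarized toric surface, smooth or not, with arbitrary orders of contact along the boundary.

\medskip
Under a mild hypothesis, the third term in the formula has a simple meaning. We denote by $X_Q$ the toric surface of $Q$.

\begin{corollary}[The Expected Number of Moduli]\label{expected}
Suppose that every edge of $Q$ has at least two interior lattice points at distance one, and set $N=|\partial Q\cap\Z^2|$. Then, for $2\le g\le g_Q$,
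$$
\dim\cM_{g,Q}=\min\{3g-3,\ 2g-3+\beta(Q),\ N+g-1-\dim\Aut(X_Q)\}.
$$
\end{corollary}

Here $N+g-1$ is the dimension of the Severi variety. For plane curves of degree $d\ge4$ we recover Sernesi's number $\min\{3g-3,\,3d+g-9\}$.

\begin{corollary}[Hirzebruch Surfaces]\label{hirzebruch}
Let $Q$ be the polygon with vertices $(0,0)$, $(b+na,0)$, $(b,a)$, $(0,a)$, where $a\ge3$, and let $2\le g\le g_Q$. If $n\ge1$ and $b\ge2$, then
$$
\dim\cM_{g,Q}=\min\{3g-3,\ 2g+2a-5,\ g+2a+2b+n(a-1)-6\}.
$$
If $n=0$ and $b\ge a$, then $\dim\cM_{g,Q}=\min\{3g-3,\ 2g+2a-5,\ g+2a+2b-7\}$.
\end{corollary}

In Section~\ref{models} we express the number of moduli as the rank of a linear map and obtain the upper bound. Section~\ref{proof} contains the proof of Theorem~\ref{nodes}. In Section~\ref{moduli} we smooth the nodes and prove Theorem~\ref{main} and its corollaries.

\section{The Variety of Models with Given Multiplicities}\label{models}

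From now on $B$ is fixed, $Q=P(B)$, and we write $\alpha,\beta_j,\beta$ for the invariants of $B$. Note that $N\ge3$ and $\alpha\le N$. We denote by $\langle\cdot,\cdot\rangle$ the standard bilinear form and by $\wedge$ the determinant of two vectors. For a map $f=(x,y)$ with multiplicities $B$ we set
$$
D=v_1+\dots+v_N,\qquad z=(\log x,\log y).
$$
Then $dz$ is a pair of sections of $\omega_C(D)$, with residue $u_i$ at $v_i$.

\begin{lemma}\label{open}
In a family of maps with multiplicities $B$, defined on irreducible curves with at most nodes, being birational onto the image is an open condition.
\end{lemma}

\begin{proof}
Place a vertex of $Q$ at the origin, and let $\PP_Q$ be the projective space of Laurent polynomials supported in $Q$. The proper powers form a closed subset of $\PP_Q$, and $f$ fails to be birational exactly when the equation $F\in\PP_Q$ of $f_*C$ lies in this subset. Suppose that $f$ tends to a birational map $f_0$ with equation $F_0$. Any limit of the $F$'s vanishes on the image of $f_0$, so it is divisible by $F_0$. It equals $F_0$, because $F_0$ has Newton polygon $Q$. Hence $F$ is eventually not a proper power.
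\end{proof}

In the moduli stack $\cM_{g,N}$, consider the locus where both coordinates of $\sum_iu_iv_i$ are principal divisors. It is the zero locus of a section of the square of the universal Jacobian, so it is locally defined by $2g$ equations. Each of its points gives a map $f$, unique up to translation in $\T^2$. We denote by $\cH_g$ the open part where $f$ is birational. The closure of its image in $\cM_g$ is $\cM_{g,B}$.

Let $\ov C\subset X_Q$ be the closure of the image of a model. This curve avoids the torus fixed points and has arithmetic genus $g_Q$. Fix a primitive vector along each edge of $Q$. The corresponding monomial is a coordinate on the associated boundary divisor, and we denote by $\chi_i\in\C^\times$ its value at $v_i$, for the edge with inner normal $u_i$.

The next lemma is of a standard kind, and its proof follows the method of E.~Arbarello and M.~Cornalba~\cite{AC81}; see also~\cite{KS13}.

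\begin{lemma}\label{genericmodel}
Every component $\cH$ of $\cH_g$ is generically smooth of dimension $N+g-3$. Any $N-1$ of the $\chi_i$ are algebraically independent functions on the variety of models lying over $\cH$. For a general such model, $\ov C$ is smooth along the boundary of $X_Q$. If $g=0$, its singularities are $g_Q$ ordinary nodes.
\end{lemma}

\begin{proof}
The models lying over $\cH$ form a $\T^2$-torsor $\widetilde\cH$ of dimension at least $N+g-1$. A first order deformation of a model gives, in local coordinates in which the $v_i$ do not move, a regular variation $\dot z$ of $z$. It is well defined up to contractions of $dz$ with vector fields vanishing on $D$. Hence
$$
\sigma=\dot z\wedge dz\in H^0(C,\omega_C(D))
$$
is globally defined. If $\sigma=0$, the equation of the image is stationary to first order. The map $\widetilde\cH_{\rm red}\to\PP_Q$ has finite fibers, so its differential is injective at a general point. Since $h^0(\omega_C(D))=N+g-1$, we conclude that $\dim\widetilde\cH=N+g-1$ and that, at a general point, every section $\sigma$ comes from a tangent vector to $\widetilde\cH_{\rm red}$.

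The line bundle $\omega_C(D)$ is very ample because $N\ge3$. Every $\sigma$ vanishes at the common zeros of the two components of $dz$, so there are no such zeros. It follows that a first order deformation with $\sigma=0$ is trivial. Hence $\cH$ is generically smooth.

Choose monomial coordinates with $u_i=(0,k)$, $k>0$, and a local parameter $t$ at $v_i$ such that $y=t^k$ and $\log x=\log\chi_i+ct+\cdots$. Then
$$
\sigma=\pm k\,(\dot\chi_i/\chi_i+\dot c\,t+\cdots)\,dt/t .
$$
Any $N-1$ residues of $\sigma$ can be prescribed, which gives the independence of the $\chi_i$. In particular, the $v_i$ have distinct images in $X_Q$. By very ampleness $\dot c\ne0$ for some $\sigma$, so $c\neq0$ in general. Therefore $\ov C$ is smooth along the boundary.

Let $g=0$. We have seen that $f$ is an immersion. At a general point of $\widetilde\cH$, each singular point of the image moves along with the model, say with velocity $n$, and $\sigma(a)=n\wedge dz(a)$ at each of its preimages $a$. Two tangent branches would thus give a linear relation between the values of the sections of $\cO(N-2)$ at two points, and three branches would give a relation between their values at three points. The first is impossible, and so is the second if $N\ge4$. If $N=3$, we may take $f=t^{u_1}(t-1)^{u_2}$. Then $f(a)=f(b)$ forces $|a|=|b|$ and $|a-1|=|b-1|$, so $b\in\{a,\bar a\}$. In all cases the singularities are nodes.
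\end{proof}

For any integral curve $C'$ with $N$ marked smooth points, consider the linear map
$$
\eps_{C'}:H^0(C',\omega_{C'})^2\longrightarrow\bigoplus_{i=1}^N\omega_{C'}|_{v_i},
\qquad \omega\longmapsto\big(\langle\omega(v_i),u_i\rangle\big)_i .
$$

\begin{lemma}\label{ranks}
For a general point of any component of $\cH_g$, the map $\eps_{\ov C}$ has rank $\alpha$. If $m\neq0$ is orthogonal to $u_j$, its restriction to $H^0(\omega_{\ov C})\,m$ has rank $\beta_j$.
\end{lemma}

\begin{proof}
Let $F$ be the equation of $\ov C$. By adjunction~\cite{Kho78}, a basis of $H^0(\omega_{\ov C})$ is given by the residues of
$$
\frac{x^{p_1}y^{p_2}}{F}\,\frac{dx}{x}\wedge\frac{dy}{y},
$$
where $p=(p_1,p_2)$ runs over the interior lattice points of $Q$. Let $(e_p)$ be the dual basis. The form indexed by $p$ is non-zero at $v_i$ exactly when $p\in\Lambda_i$. Number the points of $\Lambda_i$ consecutively by $k_i(p)=0,1,\dots$, following the primitive vector chosen along the edge. Up to a non-zero scalar, the $i$-th coordinate of $\eps_{\ov C}$ is
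$$
\gamma_i=\sum_{p\in\Lambda_i}\chi_i^{k_i(p)}\,e_p\otimes u_i .
$$
For a subset $I$ we get
$$
\bigwedge_{i\in I}\gamma_i=\sum_\pi\Big(\prod_{i\in I}\chi_i^{k_i(\pi(i))}\Big)\bigwedge_{i\in I}e_{\pi(i)}\otimes u_i,
$$
where $\pi$ runs over the assignments on $I$. A term is non-zero exactly when $\pi$ satisfies the condition in the definition of $\alpha$, and distinct assignments give distinct monomials. So the sum is non-zero if and only if some term is, provided that it involves at most $N-1$ of the $\chi_i$. This proves the first claim when some $\Lambda_i$ has at most one point. The same argument proves the second claim, since there the $j$-th coordinate is zero.

Suppose that all the $\Lambda_i$ have at least two points. Then they are the sets of lattice points on the edges of the convex hull of the interior lattice points of $Q$, which is two-dimensional. Each point lies on at most two of these edges, and two edges that meet are not parallel. Hence the $\gamma_i$ coming from different edges span independent subspaces. By the Vandermonde determinant, both $\rk\eps_{\ov C}$ and $\alpha$ equal
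\begin{equation}\label{alphasum}
\sum_{\text{edges}}\min\{\ell,\lambda\},
\end{equation}
where $\ell$ is the number of indices $i$ belonging to the edge and $\lambda=|\Lambda_i|$ for these indices.
\end{proof}

\begin{proposition}\label{upper}
Let $g\ge2$ and let $C$ be the curve at a general point of a component $\cH$ of $\cH_g$. The image of $\cH$ in $\cM_g$ has dimension $g-3+\rk\eps_C$, and
$$
\rk\eps_C\le\min\{2g,\ g+\beta,\ \alpha\}.
$$
\end{proposition}

\begin{proof}
The kernel of the differential of $\cH\to\cM_g$ is the kernel of the differential of the Abel--Jacobi map $C^N\to\Jac(C)^2$, $(v_i)\mapsto\sum u_iv_i$. The transpose of the latter differential is $\eps_C$. So the kernel has dimension $N-\rk\eps_C$, and the first claim follows from Lemma~\ref{genericmodel}. The map $\eps_C$ is the restriction of $\eps_{\ov C}$ to the $2g$-dimensional space $H^0(\omega_C)^2$, in which $H^0(\omega_C)\,m$ has codimension $g$. The second claim now follows from Lemma~\ref{ranks}.
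\end{proof}

\section{Proof of Theorem~\ref{nodes}}\label{proof}

Let $\K$ be an algebraic closure of $\C(v_1,\dots,v_N)$ and let $f$ be the parametrization~\eqref{param}, so that
$$
z'(t)=\sum_{i=1}^N\frac{u_i}{t-v_i}.
$$
Let $Z$ be the set of nodes of the image. The preimages $a_s,b_s$ of a node $s$ are finite, since the $v_i$ are generic. We call them the \emph{points of} $s$. All the $a_s$, $b_s$ and $v_i$ are distinct, and the vectors $z'(a_s),z'(b_s)$ are linearly independent.

In the space $\Omega_{\K/\C}=\bigoplus_i\K\,dv_i$, set $W_s=\K\,da_s+\K\,db_s$. For $S\subset Z$, let
$$
W(S)=\sum_{s\in S}W_s,\qquad \rk(S)=\dim W(S),
$$
and let $\K_S\subset\K$ be the algebraic closure of the field generated over $\C$ by the points of $S$. Then $\rk(S)=\trdeg_\C\K_S$, so $S$ is independent if and only if $\rk(S)=2|S|$.

Put
$$
w_s(t)=\frac1{t-a_s}-\frac1{t-b_s}.
$$
Differentiating $f(a_s)=f(b_s)$ gives, for every $m\in\K^2$,
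\begin{equation}\label{theta}
\theta_s(m):=\langle m,z'(a_s)\rangle\,da_s-\langle m,z'(b_s)\rangle\,db_s
=-\sum_{i=1}^N\langle m,u_i\rangle\,w_s(v_i)\,dv_i .
\end{equation}
As $w_s(v_i)\ne0$, the map $\theta_s:\K^2\to W_s$ is an isomorphism.

Let $C_S$ be the nodal curve obtained from $\PP^1$ by gluing $a_s$ to $b_s$ for $s\in S$. The forms $w_s\,dt$ with $s\in S$ are a basis of $H^0(\omega_{C_S})$, so~\eqref{theta} shows that
\begin{equation}\label{rankS}
\rk(S)=\rk\eps_{C_S}.
\end{equation}
Since $C_Z=\ov C$, Lemma~\ref{ranks} gives
\begin{equation}\label{total}
\rk(Z)=\alpha,\qquad \dim\sum_{s\in Z}\K\,\theta_s(m)=\beta_j\quad\text{for }0\ne m\perp u_j .
\end{equation}
Let $\nu$ be the largest size of an independent set. By~\eqref{total}, we have $2\nu\le\alpha$ and $\nu\le\beta$. For the rest of the section we suppose that
\begin{equation}\label{hyp}
2\nu+2\le\alpha\quad\text{and}\quad\nu<\beta,
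\end{equation}
and we derive a contradiction. Note that~\eqref{hyp} implies $N\ge2\nu+2$.

\subsection{Critical sets}

A \emph{relation} on a set $T\subset Z$ is an element
$$
\omega=\sum_{s\in T}m_sw_s\in\K(t)^2,\qquad m_s\in\K^2,
$$
such that $\sum_s\theta_s(m_s)=0$. By~\eqref{theta}, this means that $\langle\omega(v_i),u_i\rangle=0$ for all $i$. The relations on $T$ form a space of dimension $2|T|-\rk(T)$.

We call $T$ \emph{critical} if $|T|=\nu+2$ and $\rk(T)=2\nu+2$. Such sets exist. Indeed, each node added to an independent set of size $\nu$ raises the rank by at most one, and $\rk(Z)\ge2\nu+2$. The relations on a critical set form a plane.

\begin{lemma}\label{wedge}
Let $T$ be critical. For each $s\in T$, the linear map $\omega\mapsto m_s$ on the plane of relations has rank at most one. Any two relations on $T$ are proportional over $\K(t)$.
\end{lemma}

\begin{proof}
If this map had rank two, $T\setminus\{s\}$ would be an independent set of size $\nu+1$. Hence, for two relations $\omega$ and $\widetilde\omega$,
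$$
\omega\wedge\widetilde\omega=\sum_{s\ne s'}(m_s\wedge\widetilde m_{s'})\,w_sw_{s'} .
$$
This function has at most $2\nu+4$ poles, all simple, and it vanishes to order at least four at infinity. If it were non-zero, it would have at most $2\nu$ finite zeros. But it vanishes at all the $v_i$, because $\omega(v_i)$ and $\widetilde\omega(v_i)$ are both orthogonal to $u_i$.
\end{proof}

Fix a critical set $T$, and let $T^*\subset T$ be the set of nodes that occur in some relation. For $s\in T^*$, the relations with $m_s=0$ form a line. Grouping the nodes according to this line gives a partition into \emph{classes}
$$
T^*=A_1\sqcup\dots\sqcup A_r,\qquad 2\le r\le\nu+2 .
$$
Set $S_l=T^*\setminus A_l$. Up to a scalar there is exactly one non-zero relation $\omega_l$ on $S_l$, and all the nodes of $S_l$ occur in it. The restrictions $(m_s)_{s\in A_l}$ of the relations on $T$ form a line. Put
$$
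\K_0=\bigcap_{l=1}^r\K_{S_l},\qquad \tau=r-2\le\nu .
$$
The field $\K_0$ is algebraically closed, and
\begin{equation}\label{trdeg}
\trdeg_\C\K_0\le\tau .
\end{equation}
Indeed, $\sum_{s\in T^*}\theta_s(m_s)$ lies in $W(S_l)$ if and only if $(m_s)_{s\in A_l}$ is the restriction of a relation. The tuples with this property for all $l$ form a space of dimension $r$, which contains the plane of relations. So $\bigcap_lW(S_l)$ has dimension $r-2$, and it contains the differentials of the elements of $\K_0$.

To a non-zero relation $\omega$ we attach the function $q=\langle\omega,z'\rangle$. It is regular at the $v_i$ and vanishes to order at least four at infinity, so
\begin{equation}\label{q}
q=\sum_{s\in T^*}\Big(\frac{\langle m_s,z'(a_s)\rangle}{t-a_s}-\frac{\langle m_s,z'(b_s)\rangle}{t-b_s}\Big)\ne0 .
\end{equation}
Its residues are the coefficients of the linear relation $\sum\theta_s(m_s)=0$ between the $da_s$ and $db_s$. By Lemma~\ref{wedge}, the pair of rational vector fields
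$$
\xi=(\xi_1,\xi_2)=\frac{\omega}{q}\,\frac{d}{dt}
$$
does not depend on $\omega$. We identify a vector field with its coefficient, so that $\langle\xi,z'\rangle=1$. Let $\cT$ be the tangent bundle of $\PP^1$, and let $R$ be the least effective divisor such that $\xi_1$ and $\xi_2$ are sections of $\cT(R)$. Set $e=\deg\cT(R)=\deg R+2$.

\begin{lemma}\label{R}
The divisor $R$ is defined over $\K_0$ and contains no point of $T^*$. For each non-zero relation, the quadratic differential $q\,dt^2$ vanishes on $R$, and it has poles at both points of every node occurring in the relation. Moreover, $e\le2|S_l|-2$ for all $l$.
\end{lemma}

\begin{proof}
Let $q_l$ be the function attached to $\omega_l$. The linear relation between the differentials of the points of $S_l$ is unique up to a scalar, so it can be taken with coefficients in $\K_{S_l}$. By~\eqref{q} we may then assume that $q_l\in\K_{S_l}(t)$. As $\omega_l=q_l\xi$, each point of $R$ is a zero of $q_l\,dt^2$ or a point of $S_l$. So it is defined over $\K_{S_l}$ for every $l$, and hence over $\K_0$.

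Suppose that $a_s$ lies in $R$, with $s\in A_l$, and take a relation with $m_s\ne0$. At $a_s$, the function $\omega=q\xi$ has a simple pole and $\xi$ has a pole, so $q$ is regular. Then $\theta_s(m_s)$ is a non-zero multiple of $db_s$, which gives $db_s\in W(T\setminus\{s\})$. Also $da_s\in W(S_l)$, because $a_s\in\K_0$. Hence $W_s\subset W(T\setminus\{s\})$, against the first part of Lemma~\ref{wedge}. The same argument applies to $b_s$.

The claims on $q$ now follow from $\omega=q\xi$. Finally, $q_l\,dt^2$ has $2|S_l|-4$ zeros, which bounds $\deg R$.
\end{proof}

We treat separately the cases where $\xi_1$ and $\xi_2$ are linearly dependent or independent over $\K$.

\subsection{The case of a constant direction}

Suppose that there is a non-zero $m\in\K^2$ such that every relation on $T$ has the form $\varphi\,m$ with $\varphi\in\K(t)$. Set
$$
n_i=\langle m,u_i\rangle,\qquad I=\{i:n_i\ne0\},\qquad d=|I| .
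$$
For the relation $\omega_1$, the function $\varphi$ has at most $2|S_1|-2\le2\nu$ finite zeros, and it vanishes at $v_i$ for $i\in I$. Hence $d<N$, so $m$ is orthogonal to some $u_j$. We may take $m\in\Z^2$. By the definition of $\beta_j$ and by~\eqref{hyp}, we have $d\ge\beta_j\ge\nu+1$.

Here $R$ is the divisor of zeros of the form $\sum_{i\in I}n_i\,dt/(t-v_i)$. We claim that its $d-2$ points are algebraically independent. Number $I$ as $1,\dots,d$ with the positive $n_i$ first. For $1\le k\le d-1$, the coefficient of $t^{d-1-k}$ in the numerator of this form is
$$
\pm\sum_{J\subset I,\ |J|=k}\Big(\sum_{i\in J}n_i\Big)\prod_{i\in J}v_i .
$$
Its leading monomial in the lexicographic order is $v_1\cdots v_k$, since $n_1+\dots+n_k>0$. So these $d-1$ coefficients are algebraically independent, which proves the claim.

Lemma~\ref{R} and~\eqref{trdeg} now give
$$
|T^*|\ge r\ge d\ge\nu+1 .
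$$
Also $|T^*|\ge3$, because the non-zero vectors $\theta_s(m)$, $s\in T^*$, satisfy two independent linear relations. Hence one of the following holds:
\begin{enumerate}
\item[(a)] $T=T^*$;
\item[(b)] $T=T^*\sqcup\{s_1\}$, $d=\nu+1\ge3$, and therefore $N-d\ge\nu+1\ge3$.
\end{enumerate}

The $\theta_s(m)$ with $s\in T$ span a space of dimension $\nu<\beta_j$. By~\eqref{total}, there is a node $s_0\notin T$ such that $\theta_{s_0}(m)$ is outside this space. We claim that
\begin{equation}\label{inside}
W_{s_0}\subset W(T\setminus\{s\})\quad\text{for all }s\in T^* .
\end{equation}
Choose $s'\in T^*$ in a class different from that of $s$. Then $S=T\setminus\{s,s'\}$ is independent of size $\nu$. If~\eqref{inside} fails for $s$, the set $T'=S\cup\{s',s_0\}$ is critical. It shares with $T$ the relation on $S\cup\{s'\}$. By Lemma~\ref{wedge}, all the relations on $T'$ are then multiples of $m$. By maximality there is a non-zero relation on $S\cup\{s_0\}$, and $s_0$ occurs in it. It expresses $\theta_{s_0}(m)$ in terms of the corresponding vectors for the nodes of $S$, against the choice of $s_0$. This proves~\eqref{inside}.

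An element $\sum_{s'\in T}\theta_{s'}(m_{s'})$ can lie in $W(T\setminus\{s\})$ only if $m_s\in\K m$. So~\eqref{inside} implies
$$
W_{s_0}\subset\sum_{s\in T^*}\K\,\theta_s(m)+W(T\setminus T^*).
$$
We compare the coefficients of $dv_i$ for $i\notin I$, using~\eqref{theta}. They vanish for all the $\theta_s(m)$, and the corresponding $u_i$ are non-zero multiples of $u_j$. In case (a) we get $w_{s_0}(v_j)=0$, which is false. In case (b) we get $w_{s_0}(v_i)=c\,w_{s_1}(v_i)$ for a constant $c$ and at least three indices $i$. The quadratic polynomials $1/w_{s_0}$ and $1/w_{s_1}$ are then proportional, so $s_0=s_1$, which is false too.

\subsection{The case of a non-constant direction}

Suppose now that $\xi_1$ and $\xi_2$ are linearly independent over $\K$. Let $E=H^0(\PP^1,\cT(R))$, which has dimension $e+1$. For each class $A_l$, choose a relation in which its nodes occur. For $\eta\in E$, let $\Theta_l(\eta)$ be the sum of the residues of the form $q\eta\,dt$ at the points of $A_l$. The functional $\Theta_l$ is well defined up to a non-zero scalar. Set
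$$
V=\bigcap_{l=1}^r\ker\Theta_l\subset E,\qquad k=\dim V-1 .
$$
The function $q\xi=\omega$ has opposite residues at $a_s$ and $b_s$. Therefore $\xi_1,\xi_2\in V$ and $k\ge1$.

\begin{lemma}\label{V}
The space $V$ is defined over $\K_0$. For each $i$, the section $\langle\xi,u_i\rangle$ of $\cT(R)$ vanishes at $v_i$. Moreover,
\begin{equation}\label{ineq}
\nu+1\le e\le k+\tau,\qquad 2\nu+1\le\tau+2k .
\end{equation}
\end{lemma}

\begin{proof}
By Lemma~\ref{R}, for any relation and any $\eta\in E$, the form $q\eta\,dt$ has poles only at the points of $T^*$. The residue theorem thus gives a plane of linear relations between $\Theta_1,\dots,\Theta_r$, and each $\Theta_l$ occurs in one of them. Hence $V$ has codimension at most $\tau$ in $E$, that is, $e\le k+\tau$. Also, for each $l$, the space $V$ is cut out by the $\Theta_{l'}$ with $l'\ne l$. These can all be computed from $q_l\in\K_{S_l}(t)$. So $V$ is defined over each $\K_{S_l}$, and hence over $\K_0$.

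The identity $\langle\xi,z'\rangle=1$ shows that $\langle\xi,u_i\rangle/(t-v_i)$ is a local section of $\cT(R)$ near $v_i$. So $v_i$ is a zero of the non-zero section $\langle\xi,u_i\rangle$.

In particular, all the $v_i$ are algebraic over the field generated over $\K_0$ by the ratios of the $2k+2$ coordinates of $\xi_1,\xi_2$ in a $\K_0$-basis of $V$. By~\eqref{trdeg}, this gives $N\le\tau+2k+1$. Likewise, an isomorphism $\cT(R)\cong\cO(e)$ turns $\xi_1,\xi_2$ into polynomials of degree at most $e$, and the $v_i$ are algebraic over the field generated over $\C$ by the ratios of their coefficients. So $N\le2e+1$. We conclude using $N\ge2\nu+2$.
\end{proof}

Let $\phi:\PP^1\to\PP^k$ be the map given by $V$. It is defined over $\K_0$, and its image is a non-degenerate curve.

Let $t_1,\dots,t_n$ be the points of a class $A_l$, where $n=2|A_l|$. Their differentials satisfy exactly one linear relation in $\Omega_{\K/\K_{S_l}}=\Omega_{\K/\C}/W(S_l)$, say $\sum c_i\,dt_i=0$. By~\eqref{q} and Lemma~\ref{R}, all the $c_i$ are non-zero, and up to a scalar
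\begin{equation}\label{Theta}
\Theta_l(\eta)=\sum_{i=1}^nc_i\,\eta(t_i).
\end{equation}
Therefore any $n-1$ of the $t_i$ are algebraically independent over $\K_{S_l}$, and so over $\K_0$. In particular, no $t_i$ is a base point of $V$. By~\eqref{Theta}, the point $\phi(t_n)$ lies in the linear span of $\phi(t_1),\dots,\phi(t_{n-1})$.

\begin{lemma}\label{singleton}
Some class consists of a single node.
\end{lemma}

\begin{proof}
Let $A_l$ be a smallest class, and suppose that $|A_l|\ge2$. We have $\nu+2\ge r|A_l|$, so~\eqref{ineq} gives
$$
k\ge\nu+3-r\ge r(|A_l|-1)+1 .
$$
If $r=2$, then $V=E$ and $e=k\ge n-1$. The $n$ distinct points $t_i$ then impose independent conditions on $V$, against~\eqref{Theta}.

If $r\ge3$, then $k\ge n$. By the general position theorem~\cite[Ch.~III, \S1]{ACGH85}, a general hyperplane meets a non-degenerate irreducible curve in $\PP^k$ in points any $k$ of which are linearly independent. So the span of $n-1\le k-1$ general points of the curve contains no further point of it. Hence $\phi(t_n)=\phi(t_i)$ for some $i<n$, and $t_i,t_n$ are algebraically dependent over $\K_0$. This is impossible because $n\ge4$.
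\end{proof}

\begin{lemma}\label{involution}
We have $\nu\le2$, $e\le2\nu$, $T=T^*$, and every class is a single node. After a change of the coordinate $t$ defined over $\K_0$, we have $b_s=-a_s$ for all $s\in T$, and every $\eta\in V$ is an odd function of $t$.
\end{lemma}

\begin{proof}
If $\{s\}$ is a class, then $\phi(a_s)=\phi(b_s)$ and $a_s$ is transcendental over $\K_0$. By Lemma~\ref{singleton}, the map $\phi$ therefore has degree $\delta\ge2$ onto its image. This image has degree at least $k$, so $\delta k\le e$. By~\eqref{ineq} and $\tau\le\nu$,
$$
(\delta-1)k\le\tau<2\nu+1-\tau\le2k .
$$
Hence $\delta=2$ and $k\le\tau$, and so
\begin{equation}\label{three}
2\nu+1\le3\tau .
\end{equation}
The map $\phi$ is invariant under an involution $\iota$ of $\PP^1$ defined over $\K_0$, and $b_s=\iota(a_s)$ whenever $\{s\}$ is a class.

If at most two classes were single nodes, we would have $\nu+2\ge2r-2$, that is $\nu\ge2\tau$, against~\eqref{three}. So there are three such nodes. An involution depends on two parameters, so these nodes have rank at most five. They therefore carry a relation, and they contain some $S_l$. Hence $r\le4$ and $\tau\le2$. Now~\eqref{three} and $\tau\le\nu$ force $\tau=\nu\le2$. So there are $\nu+2$ classes, and $e\le2\nu$ by Lemma~\ref{R}.

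Choose the coordinate so that $\iota(t)=-t$. For $A_l=\{s\}$, the relation in $\Omega_{\K/\K_{S_l}}$ is $da_s+db_s=0$. By~\eqref{Theta}, we have $\eta(a_s)+\eta(-a_s)=0$ for $\eta\in V$. Since $V$ has a basis defined over $\K_0$ and $a_s$ is transcendental over $\K_0$, every $\eta\in V$ is odd.
\end{proof}

It remains to exclude the situation of Lemma~\ref{involution}, whose coordinate we now use. Write $A_1=\{s_0\}$, and choose a derivation $\partial$ of $\K$ over $\K_{S_1}$ with $\partial a_{s_0}\ne0$. Extend it to $\K(t)$ by $\partial t=0$, and set
$$
\dot z=(\partial x/x,\ \partial y/y),\qquad \eta=\langle\xi,\dot z\rangle .
$$
The function $\dot z$ has at most simple poles. They lie at the $v_i$, with polar parts proportional to $u_i$. So $\eta\in E$ by Lemma~\ref{V}. For $s\in S_1$, applying $\partial$ to $f(a_s)=f(b_s)$ gives $\dot z(a_s)=\dot z(b_s)$. Hence $q\eta=\langle\omega,\dot z\rangle$ has opposite residues at $a_s$ and $b_s$. Thus $\Theta_l(\eta)=0$ for $l\ne1$, and so $\eta\in V$.

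Therefore $\xi_1,\xi_2$ and $\eta$ are odd. Together with $\langle\xi,z'\rangle=1$, this shows that
$$
G(t)=\dot z(t)-\dot z(-t)\quad\text{and}\quad H(t)=z'(t)+z'(-t)
$$
are both orthogonal to $\xi$. For $s\in T$ we have $H(a_s)=z'(a_s)+z'(b_s)\ne0$. So $G=\lambda H$ for an odd function $\lambda\in\K(t)$. Applying $\partial$ to $f(a_s)=f(-a_s)$ gives $G(a_s)=-H(a_s)\,\partial a_s$. Hence $\lambda\ne0$, while $\lambda(a_s)=0$ for the $\nu+1$ nodes $s\in S_1$.

We also have $G'=\partial H$. The function $\dot z$ is regular at $0$, since $\partial v_i=0$ if $v_i=0$. So $G(0)=0$ and
$$
\ord_0G=1+\ord_0\partial H>\ord_0H,
$$
which gives $\lambda(0)=0$. The same argument in the coordinate $1/t$ shows that the vector field $\lambda\,d/dt$ vanishes at infinity. This field is invariant under $\iota$. It therefore descends to a non-zero rational vector field $\ov\lambda\,d/dh$ on the line with coordinate $h=t^2$, which has at least $\nu+3$ zeros: $0$, $\infty$ and the $a_s^2$ for $s\in S_1$.

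On the other hand, $\psi=\xi_1/\xi_2=-H_2/H_1$ is a non-constant rational function of $h$, of degree $d\le e/2\le\nu$. From $\partial H=G'=\lambda'H+\lambda H'$ we get $\partial\psi=\lambda\,d\psi/dt=\ov\lambda\,d\psi/dh$. Writing $\psi=p_1/p_2$ with polynomials of degree at most $d$ in $h$,
$$
\ov\lambda=\frac{p_2\,\partial p_1-p_1\,\partial p_2}{p_2\,p_1'-p_1\,p_2'} .
$$
This presents the vector field as a section of $\cO(2d)$ divided by a section of $\cO(2d-2)$. So it has at most $2d\le2\nu$ zeros. Hence $\nu+3\le2\nu$, which contradicts $\nu\le2$.

Both cases are impossible, so~\eqref{hyp} is false. This proves Theorem~\ref{nodes}. \qed

\section{The Number of Moduli}\label{moduli}

We now pass from nodal rational curves to smooth curves.

\begin{proposition}\label{smoothing}
Let $S\subset Z$ have $g\ge1$ elements. There is a component of $\cH_g$ whose closure in $\ov\cM_{g,N}$ contains a $g$-nodal rational curve, and whose general member $C$ satisfies $\rk\eps_C\ge\rk(S)$.
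\end{proposition}

\begin{proof}
Specialize the $v_i$ to general complex numbers. The pointed curve $C_S$ is stable of genus $g$. The map $f$ descends to it, so both coordinates of $\sum u_iv_i$ are principal on $C_S$. The base of its versal deformation is smooth of dimension $3g-3+N$, and the generalized Jacobians form a smooth family of groups of dimension $g$ over it. So the locus $Y$ where the two divisors stay principal is defined by $2g$ equations, and each of its components through $C_S$ has dimension at least $N+g-3$. By Lemma~\ref{open}, the maps given by the points of $Y$ near $C_S$ are birational onto their images.

The persistence of each node is one equation. The locus in $Y$ where all $g$ nodes persist has dimension at most $N-3$. Indeed, the $N$ marked points on the normalization determine the map up to translation, and a birational map identifies only finitely many pairs of points. If some node persisted along a whole component of $Y$, this locus would have dimension at least $N+g-3-(g-1)=N-2$. So $Y$ contains smooth curves arbitrarily close to $C_S$, and they belong to $\cH_g$.

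The maps $\eps$ form a morphism of vector bundles on the base of the deformation, so their rank is lower semicontinuous. We conclude by~\eqref{rankS}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main} and Corollary~\ref{general}]
For $g=0$, the statement is the birationality of the generic parametrization. Let $g=1\le g_Q$. A single node is independent, so $\alpha\ge2$ and $\beta\ge1$. The component given by Proposition~\ref{smoothing} has non-constant $j$-invariant, so $\cM_{1,B}=\cM_1$, as stated.

Let $2\le g\le g_Q$, and set $\nu=\min\{\beta,\lfloor\alpha/2\rfloor\}$. By Theorem~\ref{nodes} there is an independent set of $\min\{g,\nu\}$ nodes. Add nodes to it one at a time, raising the rank at each step as long as it is less than $\rk(Z)=\alpha$. We obtain a set $S$ of $g$ nodes with
$$
\rk(S)\ge\min\{2g,\ g+\nu,\ \alpha\}=\min\{2g,\ g+\beta,\ \alpha\}.
$$
The equality holds because $g+\lfloor\alpha/2\rfloor\ge\min\{2g,\alpha\}$. Propositions~\ref{upper} and~\ref{smoothing} then give
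$$
\dim\cM_{g,B}=g-3+\min\{2g,\ g+\beta,\ \alpha\}.
$$

For a fixed polygon $Q$, the numbers $\alpha(B)$ and $\beta(B)$ depend only on how many vectors of $B$ belong to each edge, and they are non-decreasing in these quantities. So both are largest for the family of primitive normals. This gives the formula for $\cM_{g,Q}$. Corollary~\ref{general} follows because $\cM_g$ is irreducible and the set of curves with a model of type $B$ is constructible.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{expected}]
By~\eqref{alphasum}, we have $\alpha(Q)=N-\sum\max\{0,\ell-\lambda\}$. The sum runs over the edges, $\ell$ is the lattice length of the edge, and $\lambda$ is the number of interior lattice points at distance one from it.

A root of an edge is a vector of $\Z^2$ whose product with the primitive inner normal of that edge is $-1$, and whose products with the other inner normals are non-negative. The dimension of $\Aut(X_Q)$ is two plus the total number of roots~\cite[\S4]{Cox95}. Place the edge at $[0,\ell]\times\{0\}$ with $Q$ above it, and let $(c,1)$ and $(c',1)$ be the directions of the adjacent edges on the left and on the right. Then
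$$
\lambda=\ell+\lceil c'\rceil-\lfloor c\rfloor-1,
$$
and the roots of the edge are the vectors $(-k,-1)$ with $k\in\Z$ and $c'\le k\le c$. Their number is $\max\{0,\ell-\lambda\}$. Hence $\alpha(Q)=N+2-\dim\Aut(X_Q)$.
\end{proof}

For the triangle of degree $d\ge4$, this gives $\alpha=3d-6$. Any two edges account for $2d-5$ interior points, so $\beta=2d-5\ge\alpha/2$. The middle term of the formula can then be dropped, which leaves Sernesi's number.

\begin{proof}[Proof of Corollary~\ref{hirzebruch}]
The pairs $(\ell,\lambda)$ are $(b+na,\ b+n(a-1)-1)$ for the bottom edge, $(b,\ b+n-1)$ for the top edge, and $(a,\ a-1)$ for each lateral edge. By~\eqref{alphasum}, we get $\alpha=2a+2b+n(a-1)-3$ if $n\ge1$, and $\alpha=2a+2b-4$ if $n=0$.

If $u_j$ is vertical, only the lateral edges count, and $\beta_j=2a-2$. Otherwise, for $n=0$ we have $\beta_j=2b-2\ge2a-2$. For $n\ge1$, the bottom edge and one lateral edge already give $\beta_j\ge a+(a-1)-1=2a-2$. So $\beta=2a-2$ in all cases, and Theorem~\ref{main} applies.
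\end{proof}

\end{document}
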